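\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand\C{\mathbb C}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\D{\mathbb D}
\newcommand\A{\mathbb A}
\newcommand\T{\mathbb T}
\newcommand\cB{\mathcal B}
\newcommand\cF{\mathcal F}
\newcommand\cL{\mathcal L}
\newcommand\cO{\mathcal O}
\newcommand\cP{\mathcal P}
\newcommand\cQ{\mathcal Q}
\newcommand\cR{\mathcal R}
\newcommand\cV{\mathcal V}
\newcommand\pr{\operatorname{pr}}
\newcommand\ord{\operatorname{ord}}
\renewcommand\Im{\operatorname{Im}}

\title{On Finsler spheres of constant flag curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

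\begin{abstract}
The space form problem of Finsler geometry asks for the complete metrics of constant flag curvature. On compact manifolds only positive curvature is at issue. We classify the compact simply connected Finsler manifolds of flag curvature one in every dimension $n\ge2$. They correspond to pairs formed by a skew matrix and a totally real sphere in the complex affine quadric, subject to a symmetry condition and an open condition. Their geodesics are read off from the boundaries of holomorphic discs.

It follows that the geodesic flow is always conjugate to that of a Katok metric, that geodesically reversible metrics are projectively flat, and that every sphere carries infinite-dimensional families of examples. The proof descends the Jacobi equation to the space of geodesics, as in the theory of C-class equations. This produces an affine cone, whose vertex we show to be smooth by bend-and-break.
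\end{abstract}

\maketitle

\section{Introduction}

Consider a smooth, strongly convex Finsler metric $F$, not assumed reversible, on a connected manifold $M$ of dimension $n\ge2$. It has constant flag curvature $K$ if the linearization of the geodesic equation at each unit speed solution reads
\begin{equation}\label{E:Jacobi}
J''+KJ=0
\end{equation}
for normal fields $J$ in a parallel frame. By a theorem of Akbar-Zadeh \cite{AZ}, a compact example is Riemannian if $K<0$ and locally Minkowskian if $K=0$. If $K=1$, the universal cover of a complete example is a sphere \cite{Shen}. We call a compact simply connected Finsler manifold with $K=1$ a \emph{sphere of curvature one}. The problem is to find all of them.

Two finite-dimensional families are known in all dimensions. The Katok metric $F_W$ on $S^n$ is obtained by translating the round unit sphere of $T_pS^n$ by $Wp$, where $W\in\mathfrak{so}(n+1)$ has operator norm less than one \cite{Katok,BRS}. Bryant's projectively flat metrics are associated to complex quadrics without real points \cite{Br97,Br02}. Translation by a Killing field, called Zermelo deformation, can also be applied to the latter \cite{FM}.

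Much more is known for surfaces. There are infinite-dimensional families on $S^2$ \cite{Br02}, and Lange and Mettler \cite{LaM} related the metrics with closed geodesics to Weyl connections on orbifolds and to weighted projective planes. Bryant, Foulon, Ivanov, Matveev and Ziller \cite{BFIMZ} proved that the geodesic flow on $S^2$ is conjugate to that of a Katok metric. Bryant \cite{Br06} proved that a metric on $S^2$ is projectively flat if it is \emph{geodesically reversible}, i.e.\ if its geodesics traversed backwards are geodesics up to parametrization.

For $n\ge3$, the local generality was found in \cite{Br02}, the geodesic flow is integrable \cite{BFIMZ}, and reversible metrics are Riemannian \cite{KM}. To our knowledge there has been no classification, no extension of the last two theorems on surfaces, and no sphere of curvature one beyond those listed above.

Our first step parallels the principle behind the work of \v{C}ap, Doubrov and The on C-class equations \cite{CDT}. If the linearizations of an ODE have vanishing Wilczynski invariants, then its geometry descends to the space of solutions, which acquires a Segr\'e structure. (For second order systems this is due to Grossman \cite{Gro}.) Equation \eqref{E:Jacobi} is a condition of this kind. We carry out the descent directly, without a Cartan connection, and turn the descended structure into a complex manifold. That manifold proves to be $\C^{n+1}\setminus\{0\}$ for every metric, so all the moduli lie in the position of $M$ inside it.

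To state the result, let $z\cdot z=\sum z_j^2$, let $\cQ=\{z\cdot z=1\}\subset\C^{n+1}$, and let $\D$ be the unit disc. For $W$ as above, put
\[
g_\tau=e^{\tau(W-i)},\qquad \tau\in\C .
\]
Let $M\subset\cQ$ be a compact, simply connected, totally real submanifold of dimension $n$ with $g_\pi M=M$. A \emph{disc} of $(W,M)$ is a smooth map $h:\overline\D\to\C^{n+1}$, holomorphic on $\D$, such that
\[
c_h(t):=g_th(e^{2it})\in M\qquad\text{for all }t\in\R .
\]
Then $h\cdot h=\zeta$, since this holds for $|\zeta|=1$. The \emph{rotations} $\zeta\mapsto g_th(e^{2it}\zeta)$ of $h$ are again discs. Their derivative at $t=0$ is $H_0=(W-i)h+2i\zeta h'$.

\begin{defn}\label{D:adm}
A disc $h$ is \emph{balanced} if there are smooth maps $S_1,\dots,S_{n-1}:\overline\D\to\C^{n+1}$, holomorphic on $\D$, such that $H_0,S_1,\dots,S_{n-1}$ is a basis of $h(\zeta)^\perp$ for every $\zeta\in\overline\D$, and each
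\[
E_j(t):=e^{it}g_tS_j(e^{2it})
\]
is tangent to $M$ at $c_h(t)$. The pair $(W,M)$ is \emph{admissible} if it has a smooth family of balanced discs, closed under rotation, which $h\mapsto\dot c_h(0)$ maps diffeomorphically onto the unit sphere bundle of some Finsler metric on $M$.
\end{defn}

The last requirement is only a convexity condition. Nothing is assumed about the geodesics or the curvature of that metric.

\begin{theorem}\label{T:main}
Let $n\ge2$.
\begin{enumerate}
\item If $(W,M)$ is admissible, then the curves $c_h$, for all discs $h$, are exactly the unit speed geodesics of a Finsler metric on $M$ with $K=1$.
\item Every sphere of curvature one arises in this way. The isometries between two of them are the restrictions of the polynomial automorphisms of $\C^{n+1}$ that preserve $z\cdot z$, intertwine the flows $g_t$, and match the submanifolds.
\item For each $W$, admissibility is an open condition in the $C^\infty$ topology on $g_\pi$-invariant submanifolds. The pair $(W,S^n)$ is admissible and gives $F_W$.
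\end{enumerate}
\end{theorem}

\begin{theorem}\label{T:cons}
Let $n\ge2$.
\begin{enumerate}
\item The geodesic flow of a sphere of curvature one is conjugate to that of a Katok metric, by a diffeomorphism preserving the Hilbert forms.
\item A geodesically reversible sphere of curvature one is one of Bryant's projectively flat spheres.
\item Every Katok metric lies in an infinite-dimensional family of isometry classes of spheres of curvature one. Arbitrarily close to the round metric there are such spheres that have no Killing fields and are not geodesically reversible.
\end{enumerate}
\end{theorem}

Several earlier ideas enter the proof. Collapsing the boundary of a disc bundle, and recovering a geometry from discs attached to a totally real submanifold, is the method of LeBrun and Mason \cite{LM02,LM07}; see also \cite{EG}. The complex structure on the hypersurface $Y$ below is an adapted complex structure in the sense of \cite{LS,DK}. Its compactification was used for Riemannian Zoll metrics by Burns and Leung \cite{BL}. The discs of $(0,S^n)$ occur in \cite{Seidel}. The sources of the algebraic part are named in \S\ref{S:cone}.

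The paper is organized as follows. In \S\ref{S:twistor} we construct the twistor space of a sphere of curvature one and show that it is a punctured affine cone. In \S\ref{S:cone} we prove an algebraic criterion for the vertex of a cone to be smooth, and use it to identify the twistor space. The two theorems and the examples are in \S\ref{S:main}.

\section{Twistor spaces via descent}\label{S:twistor}

Throughout this section $(M,F)$ is a sphere of curvature one.

\subsection{Jacobi fields}

Let $\pr:\Sigma\to M$ be the unit sphere bundle, $\theta$ the Hilbert form, $X$ its Reeb field, $\phi_t$ the geodesic flow, and $\gamma_v(t)=\pr\phi_t(v)$. Put $\xi=\ker\theta$ and $V=\ker d\pr$. We use standard facts on Jacobi fields \cite{BCS}. A vector $\eta\in T_v\Sigma$ gives the Jacobi field $J_\eta(t)=d\pr(d\phi_t\eta)$, which is normal exactly if $\eta\in\xi_v$. In that case \eqref{E:Jacobi} gives
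\[
J_\eta(t)=a\cos t+b\sin t,\qquad a,b\in v^\perp,
\]
where $a,b$ are extended by parallel transport $P_t$. Orthogonality refers to the fundamental tensor $\langle\ ,\ \rangle$ at $v$. We write $\eta=(a,b)$. Then $V_v=\{a=0\}$ and $d\theta((a,b),(a',b'))=\langle b,a'\rangle-\langle a,b'\rangle$.

\begin{lemma}[\cite{Shen}]\label{L:psi}
There is an isometry $\psi$ with $\phi_\pi=d\psi$. For each $p$, the map $(v,t)\mapsto\gamma_v(t)$ induces a homeomorphism from the suspension of $\Sigma_p$, with $t\in[0,\pi]$, onto $M$. In particular $\gamma_v$ is injective on $[0,\pi]$, and $d(p,\psi(p))=\pi$.
\end{lemma}

\begin{proof}
Normal Jacobi fields vanishing at $0$ vanish at $\pi$, and $\Sigma_p$ is connected. So $\phi_\pi$ covers a diffeomorphism $\psi$, and $\phi_\pi=d\psi$ because $\phi_\pi$ preserves $X$. The map on the suspension is a local homeomorphism: for $0<t<\pi$ since $\sin t\neq0$, and at the poles by the forward and backward exponential maps at $p$ and $\psi(p)$. It is therefore a covering of the simply connected $M$.
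\end{proof}

\subsection{Descent to the space of geodesics}

For $\zeta\in\C$ define
\[
\ell_\zeta:\xi_v\to v^\perp\otimes\C,\qquad \ell_\zeta(a,b)=(1+\zeta)a+i(1-\zeta)b,
\]
and let $\cV_\zeta\subset\xi\otimes\C$ be the kernel of its complexification. If $\zeta=e^{2i\tau}$, then $\ell_\zeta(\eta)=2e^{i\tau}J_\eta(\tau)$. So $\cV_\zeta$ consists of the complex Jacobi fields vanishing at time $\tau$, and
\begin{equation}\label{E:descent}
\ell_{e^{-2it}\zeta}\circ d\phi_t=e^{-it}P_t\circ\ell_\zeta .
\end{equation}
Thus the flow preserves the pencil $\{\cV_\zeta\}$, which descends to the Segr\'e structure on local spaces of geodesics. The global space of geodesics need not be a manifold, so we work equivariantly on $\Sigma$.

On $\cB=\Sigma\times\overline\D\times\R$ define an action of $\C$ and a function $q$ by
\[
g_{t+i\sigma}(v,\zeta,\rho)=(\phi_tv,\,e^{-2it}\zeta,\,\rho+\sigma),\qquad q=e^{2\rho}\zeta .
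\]
Then $q\circ g_\tau=e^{-2i\tau}q$. Let $R$ be the generator of $g_t$, $t\in\R$. Our convention is $d^cf=-df\circ I$, where $I$ is the complex structure.

\begin{prop}\label{P:interior}
On $\{|\zeta|<1\}$, the fields $\partial_{\bar\zeta}$ and $R+i\partial_\rho$ together with $\cV_\zeta$ span the $(0,1)$-bundle of a complex structure. The action and $q$ are holomorphic. Moreover $d^c\rho=-\theta$, and $dd^c\rho$ is semipositive and is positive on $\xi$.
\end{prop}

\begin{proof}
For $|\zeta|<1$ the map $\ell_\zeta$ is a real isomorphism, so we get an almost complex structure for which $\ell_\zeta$ is complex linear. It is invariant under the action by \eqref{E:descent}. For a local frame $e_j$ of $v^\perp$, the bundle $\cV_\zeta$ is spanned by
\[
L_j(\zeta)=\bigl(-i(1-\zeta)e_j,\ (1+\zeta)e_j\bigr).
\]
These fields commute with $\partial_{\bar\zeta}$. The expression $[L_j,L_k]\wedge L_1\wedge\dots\wedge L_{n-1}$ is polynomial in $\zeta$. It vanishes for $\zeta=e^{2it}$ with $t$ real, since then $\cV_\zeta=d\phi_{-t}(V)\otimes\C$ is involutive. So it vanishes identically, and the structure is integrable.

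The $(0,1)$-fields annihilate $q$. From $IR=\partial_\rho$ we get holomorphy of the action and $d^c\rho=-\theta$. By invariance we may check positivity for $\zeta\in[0,1)$. There $I(a,b)=(-\kappa b,a/\kappa)$ with $\kappa=\frac{1-\zeta}{1+\zeta}$, so $-d\theta(\eta,I\eta)=\kappa|b|^2+|a|^2/\kappa$.
\end{proof}

\subsection{Collapsing the boundary}

The \emph{twistor space} $Z$ is the quotient of $\cB$ in which $(v,e^{2it},\rho)$ and $(v',e^{2it},\rho)$ are identified if $\gamma_v(t)=\gamma_{v'}(t)$. The action and the functions $q$ and $\rho$ descend to $Z$. Put
\[
C=\{q=0\}=\Sigma\times\R,\qquad Y=\{q=1\},\qquad s=\rho|_Y .
\]
Via $(v,s)\mapsto(v,e^{-2s},s)$, the space $Y$ is $\Sigma\times[0,\infty)$ with $\Sigma\times\{0\}$ collapsed to $M$. So $Y$ retracts onto $M$, and $g_\pi$ acts on it by $(v,s)\mapsto(d\psi(v),s)$. The action identifies $Z\setminus C$ with $(\C\times Y)/\Z$.

\begin{prop}\label{P:collapse}
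The complex structure extends to $Z$, the map $\cB\to Z$ is smooth, $q$ is a holomorphic submersion, and $M$ is totally real in $Y$. The function $\rho$ is plurisubharmonic. If $y(\sigma)$, $\sigma\ge0$, is a smooth curve in $Y$ with $y(0)\in M$ and $y'(0)=Iv$ for $v\in TM$, then
\begin{equation}\label{E:sF}
s(y(\sigma))=\sigma F(v)+O(\sigma^2).
\end{equation}
\end{prop}

\begin{proof}
It suffices to treat $Y$ near $M$. On $Y\setminus M$ the $(0,1)$-bundle is spanned by $L_0=X+i\partial_s$ and the $L_j=L_j(e^{-2s})$. Let $x$ be local coordinates on $M$. By Borel's lemma there is a smooth $\C^n$-valued function $z(v,s)$ whose Taylor series in $s$ is that of $x(\gamma_v(t))$ with $t$ replaced by $is$. So $z=x+isv+O(s^2)$.

The function $L_0z$ is flat along $s=0$. So is $L_jz$, because $L_j(e^{2it})$ annihilates $x\circ\pr\circ\phi_t$ for real $t$. Furthermore
\[
L_0\bar z=2v+O(s),\qquad L_j\bar z=-4is\,(e_j+O(s)),
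\]
so the matrix $(L_0\bar z,\,s^{-1}L_j\bar z)$ is smooth and invertible up to $s=0$.

The map $(\operatorname{Re}z,\ \Im z/|\Im z|,\ |\Im z|)$ is a diffeomorphism, near the boundary, from $\Sigma\times[0,\infty)$ to the oriented blow-up of $\C^n$ along $\R^n$. Hence $z$ is a topological chart on $Y$. In this chart the $(0,1)$-bundle is spanned by fields $\partial_{\bar z^j}+\sum_k\mu_j^k\partial_{z^k}$, where the $\mu_j^k$ are smooth on the blow-up and flat along its boundary. Such functions are smooth on $\C^n$ and flat along $\R^n$. So the structure extends smoothly, is integrable by continuity, and the Newlander--Nirenberg theorem gives holomorphic charts.

The transition maps and $g_\pi$ are continuous and holomorphic off $M$, hence holomorphic. The expansion of $z$ gives \eqref{E:sF}. Finally, $s$ is continuous, nonnegative, zero on $M$ and plurisubharmonic off $M$, so it is plurisubharmonic. The same follows for $\rho$.
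\end{proof}

\subsection{The twistor space as a cone}

\begin{prop}\label{P:affine}
The manifold $Z$ is the complement of a point in a normal affine variety $\widehat Z$. The coordinate ring of $\widehat Z$ is generated by functions $y_1,\dots,y_m$ with $y_i\circ g_\tau=e^{-i\lambda_i\tau}y_i$ and $\lambda_i>0$. Moreover $\pi_1(Z)=1$ and $H^2(Z,\Z)=0$.
\end{prop}

\begin{proof}
The one-point completion of the K\"ahler cone over a compact Sasakian manifold is a normal affine variety, whose coordinate ring is generated by eigenfunctions of the Reeb flow of positive weight \cite[Theorem 3.1]{vC}. So for the first two claims we need a smooth proper function $\Phi$ on $Z$ with $\Phi\circ g_\tau=\Phi+\Im\tau$ and $dd^c\Phi$ positive transversally to the orbits. Then $e^{2\Phi}$ is the potential of such a cone.

Since $M$ is totally real, there is a compactly supported smooth function $\varrho$ on $Y$ that is strictly plurisubharmonic on some $\{s\le2\delta\}$. By averaging over the compact closure of the group generated by $\psi$, we make it $g_\pi$-invariant. Choose a smooth function $\chi$ that is constant on $[0,\delta]$, has $\chi',\chi''>0$ on $(\delta,\infty)$, and equals $s+\frac14\log(1+e^{-4s})$ for large $s$. By Proposition \ref{P:interior}, $\chi(s)+\epsilon\varrho$ is strictly plurisubharmonic on $Y$ for small $\epsilon>0$. Extend it invariantly to $Z\setminus C$ and add $\frac12\log|q|$. Near $C$ the resulting function is
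\[
\Phi=\rho+\tfrac14\log\bigl(1+e^{-4\rho}|q|^2\bigr).
\]
This is smooth, and along $C$ we have $dd^c\Phi=dd^c\rho+\frac14e^{-4\rho}dd^c|q|^2$, as required.

The space $Z\setminus C$ is homotopy equivalent to the mapping torus of $\psi$. Its fundamental group is generated by a meridian of $C$, so $\pi_1(Z)=1$. Its second rational cohomology vanishes; for $n=2$ we use that $\psi$ has no fixed points and so reverses orientation. In the Gysin sequence
\[
H^1(Z\setminus C)\to H^0(C)\to H^2(Z)\to H^2(Z\setminus C)
\]
the first map is onto, because of $d\log q$. So $H^2(Z,\mathbb Q)=0$, and $H^2(Z,\Z)$ is torsion free by simple connectivity.
\end{proof}

\section{Lines on cones and a smoothness criterion}\label{S:cone}

\subsection{The criterion}

Let $\cR$ be a finitely generated normal graded domain of dimension $N\ge2$ with $\cR_0=\C$. Let $y_1,\dots,y_m$ be generators of degrees $d_i>0$. Let $\widehat Z=\operatorname{Spec}\cR$, with vertex $o$, and $Z=\widehat Z\setminus\{o\}$. Assume that $Z$ is smooth and simply connected, with $H^2(Z,\Z)=0$.

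By the Gysin sequence, the K\"ahler orbifold $[Z/\C^*]$ has $H^1=0$, and its $H^2$ is generated by the tautological class. Hodge theory, the exponential sequence and GAGA then show that \emph{every equivariant line bundle on $Z$ has a nowhere vanishing homogeneous algebraic section}. In particular there is an algebraic volume form $\Omega$, unique up to a constant, with $c^*\Omega=c^w\Omega$ for $c\in\C^*$ and some $w\in\Z$.

Suppose that $r>0$ is rational and $e^{2\pi ir}$ fixes $x\in Z$. Write its eigenvalues on $T_xZ$ as $e^{2\pi i\beta_j}$ with $\beta_j\in(0,1]$.

\begin{theorem}\label{T:cone}
If $rw\ge\sum_j\beta_j$ for all such $r$ and $x$, then $\cR$ is a polynomial ring.
\end{theorem}

Taking $r=1$ shows that $w>0$. The hypothesis corresponds to a lower bound on the minimal log discrepancy of the vertex. Li and Zhou \cite{LZ} studied this invariant of Fano cones by means of orbifold rational curves, and conjectured that its maximal value occurs only at smooth points. We do not use their results. Our proof combines Mori's bend-and-break \cite{Mori} with Wahl's idea of detecting smoothness by a derivation of negative weight \cite{Wahl}.

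\subsection{Lines}

This subsection applies also to reductions of $\widehat Z$ over an algebraically closed field $\Bbbk$ of large characteristic. A \emph{line} is a nonconstant morphism $f:\A^1\to Z$. Its \emph{slope} is $r=\max_i\deg(y_i\circ f)/d_i$. The coefficients of $\zeta^{rd_i}$ in the $y_i\circ f$ are the coordinates of a point $x\in Z$, its \emph{leading point}, which is fixed by $e^{2\pi ir}$.

Let $\cP(r,x)$ be the affine scheme of all $f:\A^1\to\widehat Z$ with $y_i\circ f=x_i\zeta^{rd_i}+{}$terms of lower degree. Lines form an open subset, and $\mathbb G_a$ acts by translating $\zeta$. Give the coefficient of $\zeta^j$ in $y_i\circ f$ the degree $d_i-j/r>0$. Then $\cP(r,x)$ is a cone with vertex $f_0(\zeta)=\zeta^r\cdot x$, and the map $e(f)=f(0)$ preserves degrees.

Let $k$ be the denominator of $r$. On the cover of $\mathbb P^1$ with coordinate $\zeta^{1/k}$, the lines in $\cP(r,x)$ are the $\mu_k$-equivariant sections, with value $x$ at infinity, of the smooth fibre bundle associated to $\cO(rk)$ with fibre $Z$. By the deformation theory of sections \cite[II.1]{Kollar}, and since $k$ is invertible, the tangent and obstruction spaces at $f$ are $H^0(E_f)$ and $H^1(E_f)$. Here $E_f$ is the bundle on $\mathbb P^1$ of invariant vertical fields vanishing at infinity. It equals $f^*TZ$ on $\A^1$, and at infinity it has generators
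\begin{equation}\label{E:gens}
\zeta^{-\beta_j}(\zeta^r)_*\,e_j ,
\end{equation}
where $e_j$ is an equivariant frame along $\zeta^{-r}\cdot f(\zeta)$ extending an eigenbasis of $T_xZ$. Evaluating $\Omega$ on them gives $\deg E_f=rw-\sum\beta_j$. So each irreducible component $\cP$ through a line satisfies
\begin{equation}\label{E:dim}
\dim\cP\ge N+rw-\textstyle\sum_j\beta_j\ge rw .
\end{equation}

\begin{lemma}\label{L:bubble}
Suppose that $G_1,\dots,G_m\in\Bbbk[[t,\zeta]]$ satisfy the equations of $\widehat Z$ and generate an ideal primary to the maximal ideal. Then there is a line of slope at most $r'=\min_i\ord_\zeta G_i(0,\zeta)/d_i$.
\end{lemma}

\begin{proof}
Let $\nu$ be the valuation on an algebraic closure of $\Bbbk((t))$. By Weierstrass preparation, each nonzero $G_i$ is a unit times $t^{k_i}\prod_j(\zeta-a_{ij})$ with $\nu(a_{ij})>0$. For $\nu(a)>0$ and $\varsigma\in[0,\infty]$ put
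\[
\varphi(a,\varsigma)=\min_i\frac1{d_i}\Bigl(k_i+\sum_j\min\{\varsigma,\nu(a-a_{ij})\}\Bigr).
\]
Then $\varphi(a,\infty)=\min_i\nu(G_i(a))/d_i$ is finite and positive. It does not decrease if $a$ is replaced by a nearest root $a_{ij}$. So it attains its maximum $\mu$ at some root $a_0$.

The function $\varphi(a_0,\cdot)$ is concave and piecewise linear, and starts from $0$ with slope $r'$. Let $\varsigma_0$ be the first place where it reaches $\mu$. The reductions $f_i$ of $t^{-\mu d_i}G_i(a_0+t^{\varsigma_0}\zeta)$ are polynomials satisfying the equations of $\widehat Z$. A common zero $c$ would give $\varphi(a_0+t^{\varsigma_0}c,\infty)>\mu$, so there is none. Finally, $\max_i\deg f_i/d_i$ is the left derivative of $\varphi(a_0,\cdot)$ at $\varsigma_0$, which lies in $(0,r']$.
\end{proof}

Slopes form a discrete set. So if there are lines, there is one of least slope.

\begin{lemma}\label{L:finite}
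Let $\cP\subset\cP(r,x)$ be an irreducible component through a line of least slope. Then $e:\cP\to\widehat Z$ is finite.
\end{lemma}

\begin{proof}
Let $f_1\in\cP$ with $f_1(0)=o$. Choose a $\Bbbk[[t]]$-point of $\cP$ with special point $f_1$ whose generic point is a line. Lemma \ref{L:bubble} and the minimality of $r$ give $\ord_0(y_i\circ f_1)\ge rd_i$ for all $i$, so $f_1=f_0$. A graded map of cones whose fibre over the vertex is the vertex is finite.
\end{proof}

\begin{lemma}\label{L:exist}
There is a line over $\C$.
\end{lemma}

\begin{proof}
Take a curve in $Z$ not contained in an orbit, and a finite cover $B$ of its smooth completion on which all the numbers $\min_i\ord_b(y_i)/d_i$ are integers. This gives a line bundle $\cL$ of positive degree on $B$ and sections $\sigma_i$ of $\cL^{d_i}$, without common zero, that satisfy the equations of $\widehat Z$. Spread out these data and $\Omega$ over a finitely generated subring of $\C$ in which the $d_i$ are invertible, and pass to a geometric closed fibre.

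Pulling back by a power of Frobenius, we make $\deg\cL$ so large that $w\deg\cL+N(1-g(B))>N$. The left side is a lower bound for the dimension at $\sigma$ of the cone of all solutions in $\bigoplus_iH^0(\cL^{d_i})$. So evaluation at a point $b\in B$ is not finite on a component through $\sigma$, and that component contains a nonzero solution vanishing at $b$. Lemma \ref{L:bubble} now gives a line over this fibre. By Lemma \ref{L:finite} and \eqref{E:dim}, the least slope is at most $N/w$.

Lines of slope at most $N/w$ are parametrized by a scheme of finite type over the base. It has points over all closed points of a dense open set, hence over the generic point, hence over $\C$.
\end{proof}

\subsection{Descent of the translation field}

\begin{proof}[Proof of Theorem \ref{T:cone}]
Take $\cP$ as in Lemma \ref{L:finite}, over $\C$ and with its reduced structure. By the hypothesis and \eqref{E:dim}, the map $e$ is finite and surjective, and $\deg E_f=0$. For general $f\in\cP$ the differential of $e$ is onto, so global sections generate the fibre of $E_f$ at $0$. Since its degree is zero, $E_f$ is trivial.

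We say that a vector field has weight $\omega$ if it raises degrees by $\omega$, and similarly for tensors. We claim:
\begin{equation}\label{E:vanish}
\text{a homogeneous section $\Theta$ of $TZ^{\otimes l}$ of weight $\omega<-l/r$ is zero.}
\end{equation}
Indeed, since $\beta_j\le1$, the coefficients of $\Theta\circ f$ with respect to \eqref{E:gens} are $O(|\zeta|^{r\omega+l})$. So $\Theta\circ f$ is a section of the trivial bundle $E_f^{\otimes l}$ vanishing at infinity, and is zero. General lines cover a dense subset of $Z$, which proves the claim.

Let $\varpi:\widetilde Z\to\widehat Z$ be the normalization of $\widehat Z$ in the Galois closure of $\C(\cP)$, with group $\Gamma$. It is again a cone, with rational degrees, and $\Gamma$ preserves the grading. The map $f\mapsto f'(0)$ defines a nonzero section $\delta$ of $\varpi^*TZ$ of weight $-1/r$. Its $\Gamma$-translates generically span the pullback of a saturated $\C^*$-invariant subsheaf $\cF\subset TZ$, say of rank $l$. The line bundle $\det\cF$ has a homogeneous generator. Its image $\Theta$ in $\bigwedge^lTZ$ is nonzero on an open set $Z_1$ whose complement has codimension at least two. By \eqref{E:vanish}, $\Theta$ has weight at least $-l/r$.

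The wedge product of any $l$ translates of $\delta$ is a multiple of $\varpi^*\Theta$. The factor is regular in codimension one, hence regular, and has degree $\le0$. So it is constant. By Cramer's rule, the complex span $U$ of the translates has dimension $l$, and evaluation is injective on $U$ at every point over $Z_1$.

An element of $\Gamma$ that fixes such a point does not change the value there of any element of $U$, so it acts trivially on $U$. Let $\Gamma_0$ be the kernel of the action on $U$. It follows that $\widetilde Z/\Gamma_0$ is a connected unramified cover of $Z_1$ with group $\Gamma/\Gamma_0$. As $Z_1$ is simply connected, $\Gamma=\Gamma_0$. Thus $\delta$ descends to a derivation of $\cR$.

This derivation has negative weight, so it generates an action of $\mathbb G_a$, for which $e$ is equivariant. The orbit of $o=e(f_0)$ is $f_0(\A^1)$, which meets $Z$. Hence $o$ is a smooth point, and $\cR$ is a polynomial ring.
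\end{proof}

\subsection{Identification of the twistor space}

We return to the setting of \S\ref{S:twistor} and put $N=n+1$.

\begin{theorem}\label{T:linear}
There is a biholomorphism $Z\cong\C^{n+1}\setminus\{0\}$ under which $q=z\cdot z$ and $g_\tau=e^{\tau(W-i)}$, for some $W\in\mathfrak{so}(n+1)$ of norm less than one.
\end{theorem}

\begin{proof}
Let $\T$ be the closure of $\{g_t\}_{t\in\R}$, a torus acting diagonally on the $y_i$. We first note two properties of this action.

\emph{All positive periods of $g_t$ exceed $\pi$.} On $C$ they are lengths of closed geodesics, so Lemma \ref{L:psi} applies. Off $C$ they are multiples of $\pi$, and $g_\pi$ has no fixed point on $Y$.

\emph{There is a semi-invariant bilinear form.} Along $\Sigma=\{\zeta=0,\rho=0\}$, the complex tangent bundle of $Z$ is the sum of $\xi$ and the span of $R$ and $\partial_\zeta$. Define a nondegenerate complex symmetric form $\mathsf b$ as the orthogonal sum of $\ell_0^*\langle\ ,\ \rangle$ and the form for which $R,\partial_\zeta$ are null with product $1$. By \eqref{E:descent}, $g_t^*\mathsf b=e^{-2it}\mathsf b$. So $\mathsf b$ and $q$ transform under $\T$ by the same character.

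Now choose a periodic one-parameter subgroup $g'_t$ of $\T$ with $q\circ g'_t=e^{-2it}q$ and positive weights $\lambda_i'$ close to the $\lambda_i$. By compactness of $\{\rho=0\}$, we may assume that its periods also exceed $\pi$. Choose $\kappa\in\mathbb N$ such that all $d_i=\kappa\lambda'_i$ are integers. This grades the coordinate ring, and $e^{2\pi ir}$ acts as $g'_{-2\pi\kappa r}$.

The volume form $\Omega$ is a $\T$-eigenvector by uniqueness. So $\Omega^2/\det\mathsf b$ is a nowhere vanishing function on $\Sigma$ that $\phi_t$ multiplies by $e^{i\alpha t}$ for some $\alpha\in\R$. It has a global logarithm, since $H^1(\Sigma,\Z)=0$, and this logarithm is bounded. Hence $\alpha=0$. So $\Omega^2$ transforms under $\T$ like $q^N$, and $w=\kappa N$.

Suppose that $e^{2\pi ir}$ fixes $x$, and put $r_1=\kappa r$. Then $r_1>\frac12$, and the hypothesis of Theorem \ref{T:cone} reads $\sum\beta_j\le Nr_1$. This is clear if $r_1\ge1$. Otherwise $2r_1\notin\Z$, so $q(x)=0$, and we may assume $x\in\Sigma$. The differential at $x$ multiplies $\mathsf b$ by $e^{4\pi ir_1}$. So there is an involution $j\mapsto j'$ with $\beta_j+\beta_{j'}\equiv2r_1$ modulo $\Z$. Since $\beta_j+\beta_{j'}\le2<2r_1+1$, we get $\beta_j+\beta_{j'}\le2r_1$. Summing over $j$ gives the hypothesis.

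Therefore $\widehat Z\cong\C^N$, and we may take $\T$-eigenfunctions as coordinates. The function $q$ is a weighted homogeneous polynomial without critical points off the origin. Its Milnor fibre is $Y$, which is homotopy equivalent to $S^n$. So the origin is a critical point of Milnor number one, hence nondegenerate \cite{Milnor}. By the equivariant Morse lemma there are coordinates in which $\T$ is linear and $q=z\cdot z$. They are polynomial, because the weights are positive. Now $e^{it}g_t$ lies in a compact torus of $SO(N,\C)$, which we conjugate into $SO(N,\R)$. Thus $g_t=e^{t(W-i)}$ with $W$ real, and positivity of the weights means that $W$ has norm less than one.
\end{proof}

\section{Holomorphic discs and the main results}\label{S:main}

\subsection{From metrics to discs}

\begin{prop}\label{P:direct}
Let $(M,F)$ be a sphere of curvature one, embedded in $Y=\cQ$ by Theorem \ref{T:linear}. Then $(W,M)$ is admissible. Its discs are exactly the maps $h_v(\zeta)=(v,\zeta,0)$ for $v\in\Sigma$, and $c_{h_v}=\gamma_v$.
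\end{prop}

\begin{proof}
By construction $h_v$ is a disc with $g_th_v(e^{2it})=\gamma_v(t)$, and its rotations are the $h_{\phi_tv}$. Let $H_\eta$ be the derivative of $v\mapsto h_v$ in the direction $\eta\in\xi_v$. For a basis $e_j$ of $v^\perp$, put $S_j=H_{(e_j,0)}-iH_{(0,e_j)}$. On $\D$ this is the tangent vector in $\xi$ that $\ell_\zeta$ maps to $2e_j$. On the boundary, $g_tH_\eta(e^{2it})=J_\eta(t)$ gives $E_j(t)=P_te_j$. The field $H_0$ is the derivative in the direction $X$. So $H_0,S_1,\dots,S_{n-1}$ is a basis of $\ker dq=h_v^\perp$, both on $\D$ and on the boundary. Hence the pair is admissible.

Let $h$ be any disc. It avoids the origin because $h\cdot h=\zeta$. The subharmonic function $\rho\circ h$ vanishes on the boundary, so it is nonpositive. The holomorphic map $f(\tau)=g_\tau h(e^{2i\tau})$ from the upper half-plane to $Y$ therefore satisfies $s(f(\tau))\le\Im\tau$. By \eqref{E:sF}, $F(\dot c_h)\le1$. But $c_h(t+\pi)=\psi(c_h(t))$ is at distance $\pi$ from $c_h(t)$. So $c_h$ is a unit speed geodesic $\gamma_v$. Then $h=h_v$ on the boundary, and hence everywhere.
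\end{proof}

\subsection{From discs to metrics}

\begin{prop}\label{P:converse}
Let $(W,M)$ be admissible, with family $\{h_v\}_{v\in\Sigma}$ indexed by $v=\dot c_{h_v}(0)$. Then the Finsler metric with unit sphere bundle $\Sigma$ has $K=1$ and geodesics $c_{h_v}$. The map $(v,\zeta,\rho)\mapsto g_{i\rho}h_v(\zeta)$ induces an isomorphism from its twistor space to $\C^{n+1}\setminus\{0\}$.
\end{prop}

\begin{proof}
Rotation defines a flow $\phi_t$ on $\Sigma$ with $\phi_tv=\dot c_{h_v}(t)$. Let $X$ be its generator. For $\eta\in T_v\Sigma$, let $H$ be the derivative of the family in the direction $\eta$. It is a holomorphic section of $h_v^\perp$, and $J_\eta(t)=g_tH(e^{2it})$ is tangent to $M$.

Write $H=k_0H_0+\sum k_jS_j$. Then $k_0$ and $\zeta^{-1/2}k_j$ are real on the unit circle. So $k_0$ is a real constant, and $2k_j=(1+\zeta)a_j+i(1-\zeta)b_j$ with real constants $a_j,b_j$. This gives
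\begin{equation}\label{E:J}
J_\eta=k_0\,\dot c_{h_v}+\sum_j(a_j\cos t+b_j\sin t)E_j .
\end{equation}
The field $J_\eta$ determines $\eta$, and $\dim\Sigma=2n-1$, so all values of the constants occur.

Define $\theta(\eta)=k_0$. By \eqref{E:J}, $\ker\theta=V\oplus d\phi_{-t}V$ for every $t\notin\pi\Z$, and $\theta(X)=1$. So $\theta$ is a smooth flow-invariant form that annihilates $V$ and $[X,V]$. It is thus given at $v$ by the covector that takes the value $1$ on $v$ and annihilates the tangent space of the indicatrix. In other words, $\theta$ is the Hilbert form. Since $i_Xd\theta=0$, the flow $\phi_t$ is the geodesic flow.

Both $E_j\cos t$ and $E_j\sin t$ are therefore normal Jacobi fields. Inserting them into the Jacobi equation $J''+\mathsf RJ=0$ gives $E_j'=0$ and $\mathsf RE_j=E_j$. Hence $K=1$.

The stated map is $\C$-equivariant and descends to $Z$. By the formula for $k_j$, its differential on $\xi$ is $\ell_\zeta$ followed by a complex linear injection. So it is holomorphic on the interior of $\cB$, and hence on $Z$. It is a local biholomorphism on the interior, because $H_0,S_j,h_v'$ is a basis of $\C^{n+1}$. It is also one along $M$, where it is the identity, and hence along the orbits through $M$. It is proper by equivariance. So it is a covering of $\C^{n+1}\setminus\{0\}$, and thus an isomorphism.
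\end{proof}

\subsection{The classification}

\begin{proof}[Proof of Theorem \ref{T:main}]
Part (1) and the first claim of (2) follow from Propositions \ref{P:direct} and \ref{P:converse}. An isometry induces a biholomorphism of twistor spaces compatible with $q$ and $g_\tau$. It extends over the origin, and it is polynomial because the weights are positive. Conversely, an automorphism as in (2) maps discs to discs, and so maps unit speed geodesics to unit speed geodesics.

We turn to (3). Discs are the holomorphic sections over $\overline\D$ of the submersion $q:\C^{n+1}\setminus\{0\}\to\C$ whose value at $e^{2it}$ lies in $g_{-t}M$. This is a Riemann--Hilbert problem with totally real boundary condition, which varies continuously with $M$. In the frame $H_0,S_j$, its linearization is the sum of $\bar\partial$ on functions with boundary values in $\R$ and of $n-1$ copies of $\bar\partial$ on functions with boundary values in $\zeta^{1/2}\R$. These operators are surjective.

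Let $M'$ be $g_\pi$-invariant and close to $M$. We apply the implicit function theorem and elliptic regularity, as in \cite{Glob} or \cite[\S2.1]{Seidel}. They show that the discs of $(W,M')$ in a fixed neighbourhood of the compact family $\{h_v\}$ form a compact manifold $C^\infty$-close to it. The new family is closed under small rotations, hence under all. Its initial velocities form a hypersurface close to $\Sigma$, which is again a Finsler unit sphere bundle.

It remains to see that the new discs are balanced. Their variations in the family that vanish at $\zeta=1$ have a basis close to $i(1-\zeta)S_j$. Dividing by $i(1-\zeta)$ gives maps $S_j'$ close to $S_j$. They satisfy the boundary condition because $i(1-e^{2it})=2e^{it}\sin t$.

Finally, let $M=S^n$. For orthonormal $p,u\in\R^{n+1}$ put
\[
h(\zeta)=\tfrac12\bigl((1+\zeta)p+i(1-\zeta)u\bigr),\quad\text{so that}\quad c_h(t)=e^{tW}(p\cos t+u\sin t).
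\]
These discs are permuted by rotation. Take for $S_j$ a constant real basis of $\{p,u\}^\perp$. Modulo the $S_j$,
\[
H_0\equiv\tfrac12(1+Wp\cdot u)\bigl(i(\zeta-1)p+(1+\zeta)u\bigr)\neq0,
\]
so $h$ is balanced. The velocities $\dot c_h(0)=u+Wp$ form the unit sphere bundle of $F_W$.
\end{proof}

\subsection{The geodesic flow}

\begin{proof}[Proof of Theorem \ref{T:cons}(1)]
The metrics given by $(W,M)$ and $(W,S^n)$ have the same twistor space, with the same $q$ and $g_\tau$. They define two functions $\rho_0,\rho_1$ on $C$, and two identifications of $C/g_{i\R}$ with a unit sphere bundle. By Proposition \ref{P:interior}, the forms
\[
\theta_a=-d^c\bigl((1-a)\rho_0+a\rho_1\bigr),\qquad a\in[0,1],
\]
descend to contact forms on $C/g_{i\R}$ with the same Reeb field $R$, and $\theta_0,\theta_1$ are the two Hilbert forms. Since $\dot\theta_a(R)=0$, we can solve $i_{U_a}d\theta_a=-\dot\theta_a$ with $U_a\in\ker\theta_a$. The flow of $U_a$ pulls $\theta_1$ back to $\theta_0$.
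\end{proof}

\subsection{Geodesically reversible metrics}

\begin{proof}[Proof of Theorem \ref{T:cons}(2)]
The arcs $\gamma_v|_{[0,\pi]}$ with $v\in\Sigma_p$, traversed backwards, are infinitely many geodesic arcs from $\psi(p)$ to $p$ with disjoint interiors. Suppose that $\psi^2(p)\neq p$. By Lemma \ref{L:psi}, none of them has length $\pi$, and at most one is shorter. At most one is longer, since a longer one contains $\psi^2(p)$ in its interior. This contradiction shows that $\psi^2=\mathrm{id}$.

So $g_{2\pi}=e^{2\pi W}$ is the identity on $M$, and hence on $\cQ$, which forces $W=0$. Then $P=M/\{\pm1\}$ is a totally real submanifold of $\C P^n$, disjoint from the quadric $Q=\{z\cdot z=0\}$. Each projectivized disc $[h_v]$ meets $Q$ once, transversally. Its boundary is a closed geodesic of $P$, which is embedded by Lemma \ref{L:psi}.

The discs for $v$ and $-v/F(-v)$ have the same boundary with opposite orientations. Weld their domains along the resulting diffeomorphism of the circle. We get a continuous map $\C P^1\to\C P^n$ that is holomorphic off a smooth curve, hence holomorphic. It has intersection number two with $Q$, so it parametrizes a line. Thus every geodesic of $P$ lies on a complex line. Any two points of $P$ are joined by a geodesic. So projection from a point $p\in P$ maps $P\setminus\{p\}$ into the real form of $\C P^{n-1}$ determined by $T_pP$.

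Since $P$ is not contained in a finite union of hyperplanes, we can choose homogeneous coordinates in which it contains the $n+1$ coordinate points and $[1:\dots:1]$. The real form belonging to a coordinate point contains the images of the other $n+1$ points, so it is the standard one. Hence all ratios of coordinates are real on $P$, and $P=\R P^n$.

In these coordinates the geodesics are the real lines, and $q$ is a complex quadratic form without nonzero real zeros. The disc tangent to $\tau\mapsto[p+\tau v]$ is the half-plane $\Im\tau\ge0$, centred at its intersection $\tau_0$ with $Q$. Arc length along the boundary is $\frac12\arg\frac{\tau-\tau_0}{\tau-\bar\tau_0}$. Differentiating at $\tau=0$ gives $F(p,v)=\Im\sigma$, where $\sigma=-1/\tau_0$ is the root of $q(v-\sigma p)=0$ in the upper half-plane. This is Bryant's metric associated to $Q$ \cite{Br02}.
\end{proof}

\subsection{Examples}

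The following two examples prove Theorem \ref{T:cons}(3).

\begin{example}
Fix $W$. For a small vector field $U$ on $S^n$, put
\[
M_U=\bigl\{\sqrt{1+|U(p)|^2}\;p+iU(p):p\in S^n\bigr\}\subset\cQ .
\]
This is $g_\pi$-invariant if $U$ is invariant under $-e^{\pi W}$. The closure of the group generated by $-e^{\pi W}$ has dimension at most $\lfloor\frac{n+1}2\rfloor<n$. So the invariant fields form an infinite-dimensional space. By Theorem \ref{T:main}(3), all sufficiently small ones give spheres of curvature one. The automorphisms in Theorem \ref{T:main}(2) are polynomials of bounded degree and form a finite-dimensional group. Hence we obtain an infinite-dimensional family of isometry classes.
\end{example}

\begin{example}
Let $W=0$, so that the automorphisms form $O(n+1,\C)$. Choose $U$ nonzero exactly on $n$ antipodal pairs of small disjoint balls, with linearly independent centres. A Killing field is an element of $\mathfrak{so}(n+1,\C)$ tangent to $M_U$. It is real, because $M_U$ contains an open subset of $S^n$. Its flow then preserves $S^n\setminus M_U$ and fixes the $n$ centres, so it is zero. In particular the metric is not a Zermelo deformation by a nonzero Killing field, since that field would remain Killing.

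Moreover, $M_U/\{\pm1\}$ contains an open subset of $\R P^n$ and differs from it, so it is not a real form of $\C P^n$. By the preceding proof, the metric is not geodesically reversible, and so is not one of Bryant's.
\end{example}

\subsection{Remark: The set of admissible pairs}

Theorem \ref{T:main} presents the spheres of curvature one with given $W$ as an open set of submanifolds of $\cQ$, modulo a finite-dimensional group. It does not give a test for admissibility that avoids finding the discs, and we do not know whether this open set is connected. The analogous question about large data arises for the correspondences in \cite{LM02,LM07}. None of the results above depends on its answer.

\end{document}
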